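# On the plectic conjecture for Hilbert modular and unitary Shimura varieties

Claude

*Autonomous unpublished manuscript*

This text constructs commuting actions of several copies of a global Galois group on the étale cohomology complex of a quaternionic or unitary Shimura variety over a totally real field $F$.

Point counting, in the form Morel [Mor] gave it for non-compact unitary Shimura varieties over $\mathbb Q$, determines the Galois action on cohomology in a Grothendieck group. Over $F$, the answer is made of tensor products, with one factor for each real place where the group is not compact. Nekovář and Scholl conjectured ([NS], conjecture 6.1) that the complex itself has this structure: the action of the Galois group $\Gamma$ of the reflex field should extend to the *plectic reflex group*
$$1\to\Pi^0\to\Gamma^{\rm pl}\to\mathfrak S\to1 .$$
Here $\Pi^0$ is a product of absolute Galois groups indexed by those places, and $\mathfrak S$ is a finite group permuting them (cf 1.1). Let $\Pi=\Pi^0\Gamma$, an open subgroup of $\Gamma^{\rm pl}$.

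The main result is theorem 1.1. It has the following consequences.

**Theorem A.** *Let $X_K$ be a Shimura variety of neat level, compact or not, attached to a quaternion algebra over $F$ (put $n=2$) or to a unitary group in $n$ variables over $F$, of any signature. Let $\ell>n$ be a prime, and let $L$ be an automorphic local system with torsion or $\ell$-adic integral coefficients, as in 1.2. Then $R\Gamma(X_{K,\overline{\mathbb Q}},L)$ is the restriction to $\Gamma$ of a complex of continuous $\Pi$-modules, functorially in $L$. The Frobenius elements of degree one in the factors of $\Pi^0$ act on its cohomology as the partial Frobenius operators.*

**Theorem B.** *Let $F$ have degree $g$, and suppose that its Galois closure has group $S_g$ (for example, $g=2$). Then, for every odd $\ell$, these complexes for the Hilbert modular varieties of $F$ lift to the whole plectic group $\mathrm{Gal}(\overline{\mathbb Q}/F)^g\rtimes S_g$.*

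We fall short of the full conjecture in the following respects. We do not construct the permutations in $\mathfrak S$ that are not induced by $\Gamma$. We exclude $\ell\le n$. We treat neither cup products nor the intersection complex.

The local theory supplies partial Frobenius operators one prime at a time. The problem is to show that operators at different primes satisfy the relations of a global Galois group. On sufficiently generic cusp forms this can be read off from their Galois representations. But the complex also contains Eisenstein, non-tempered and torsion classes, together with the extensions between them. We show that all of this is determined by the generic cusp forms.

To do so, we add level at $r$ primes congruent to $1$ modulo a high power of $\ell$, as in the Taylor–Wiles method. This deforms the complex over a power series ring. Away from a closed subset of codimension $r$, the completed cohomology lies in the middle degree, and generic cusp forms are dense in it. When $r$ is large, a Hartogs argument recovers the whole complex from this open set.

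For the rational intersection cohomology groups of Hilbert modular varieties, a plectic action follows from the calculation of Brylinski and Labesse and the semisimplicity theorem of Nekovář [Ne]; see [FN] for unitary groups. Leonhardt [Le] treated CM points and connected components. Li-Huerta proved a function field analogue [LH1] and a local version [LH2]. Daniels, van Hoften, Kim and Zhang [DHKZ] lifted the complex to the *local* plectic group at split primes. The closest global work is that of Jiang and Pan [JP], who use partial Sen operators to construct a plectic Lie algebra action for Hilbert modular varieties and apply it to the plectic Galois action. To our knowledge, the integral statement about complexes is new even for Hilbert modular surfaces.

Several ideas are borrowed. Proposition 3.1 is a quantitative form of Koshikawa's proof of torsion vanishing [Ko1]. The use of types for density comes from Emerton and Paškūnas [EP]. Part of lemma 4.3 is a case of Nekovář's criterion [Ne]. The Weyl group action at primes $q\equiv1$ appears in Khare–Thorne [KT], and our passage to the limit is a variant of Scholze's patching with ultrafilters.

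Section 1 defines the groups and states the main result, and section 2 recalls the facts that we use. Section 3 proves a vanishing theorem at the auxiliary primes. Section 4 constructs the plectic action in the middle degree, and section 5 extends it to the complex. Section 6 gives applications.

## 1. The groups

### 1.1. Shimura data and plectic groups

Let $F\ne\mathbb Q$ be totally real and $\overline{\mathbb Q}\subset\mathbb C$. We consider two cases.

* **(Q)** $E=F$, $n=2$ and $G=R_{F/\mathbb Q}B^\times$, with $B$ a quaternion algebra. The set $\Sigma$ consists of the embeddings $\tau:F\to\overline{\mathbb Q}$ at which $B$ splits, and $k_\tau=1$.
* **(U)** $E/F$ is a CM extension and $G=R_{F/\mathbb Q}\mathrm U(V)$, with $V$ Hermitian of dimension $n\ge2$. The set $\Sigma$ contains one embedding $\tau:E\to\overline{\mathbb Q}$ above each real place where $V$ is indefinite, and the signature at $\tau$ is $(k_\tau,n-k_\tau)$.

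Assume $\Sigma\neq\varnothing$. We take the Shimura datum whose cocharacter $\mu$ is $(1^{k_\tau},0^{n-k_\tau})$ at $\tau\in\Sigma$ and trivial at the other places. It is of abelian type, of dimension $d=\sum k_\tau(n-k_\tau)$.

Let $\mathfrak S$ be the group of permutations of $\Sigma$ that preserve $\tau\mapsto k_\tau$. Put
$$\Gamma^{\rm pl}=\{(s,(g_\tau)_{\tau\in\Sigma}) : s\in\mathfrak S,\ g_\tau\in\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q),\ g_\tau\circ\tau=s(\tau)\},\qquad \Pi^0=\prod_{\tau\in\Sigma}\mathrm{Gal}(\overline{\mathbb Q}/\tau E).$$
This is the group of [NS], divided by the part coming from the compact places. The Galois group $\Gamma$ of the reflex field embeds diagonally. We have $\Gamma\cap\Pi^0=\Gamma'$, the absolute Galois group of the compositum of the $\tau E$. Put $\Pi=\Pi^0\Gamma$.

### 1.2. The main result

Fix a prime $\ell>n$. Let $\mathcal O$ be the ring of integers of a finite extension $\mathcal K$ of $\mathbb Q_\ell$ containing the unramified quadratic extension. Every prime $p\neq\ell$ is then a square in $\mathcal O$. Put $\Lambda_m=\mathcal O/\ell^m$, and write ${}^\vee$ for Pontryagin duals.

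Let $S$ be a finite set of primes containing $2$, $\ell$ and the primes where $E$ or $G$ ramifies. Fix a hyperspecial $K^S$. In case (Q), let $Z_1$ be the torus of central elements of norm $1$ to $\mathbb Q$. In case (U), let $Z_1=1$. Fix a compact open $C_S\subset Z_1(\mathbb Q_S)$, and consider the neat levels $K=K_SK^S$ with $K_S\cap Z_1(\mathbb Q_S)=C_S$. Every neat level arises in this way for suitable choices.

Put $G_S=G(\mathbb Q_S)/C_S$. The group $K_S/C_S$ acts freely on the tower of these Shimura varieties. Hence a finitely generated $\mathcal O$-module $L$ with a continuous action of $K_S/C_S$ defines a local system on $X_K$.

All cohomology is taken over $\overline{\mathbb Q}$. Let $D^+(H)$ be the derived category of smooth torsion $\mathcal O$-representations of a group $H$. Put
$$\widetilde C=\varinjlim_{K_S}R\Gamma(X_K,\mathcal K/\mathcal O),\qquad \widetilde C_m=\varinjlim_{K_S}R\Gamma(X_K,\Lambda_m)\qquad\text{in }D^+(G_S\times\Gamma).$$

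**Theorem 1.1.** *Each $\widetilde C_m$ lifts to an object $Y_m$ of $D^b(G_S\times\Pi)$, which up to isomorphism is independent of the choices made in its construction. The maps $\widetilde C_m\to\widetilde C_{m+1}$ also lift, so $\widetilde C$ lifts to $Y=\operatorname{hocolim}Y_m$. Every partial Frobenius operator (cf 2.2) agrees, as an endomorphism of $\widetilde C_m$ in $D^b(G_S)$, with the action of the corresponding element of $\Pi^0$.*

## 2. Known facts

### 2.1. Completed cohomology

In both cases $G^{\rm der}=R_{F/\mathbb Q}\mathrm{SU}(V_0)$ for a Hermitian space $V_0$ over a CM extension $E_0$ of $F$. In case (Q), take $E_0\subset B$.

Consider the cofinal system of levels obtained by multiplying principal congruence subgroups by $C_S$. Each connected component of $X_K$ is then the quotient of a connected Shimura variety for $G^{\rm der}$ by a $2$-group of bounded order, which is trivial in case (U). As $\ell$ is odd, its cohomology is a direct summand of the cohomology of that variety.

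So theorem 1.4 of Hansen and Johansson [HJ], which extends Scholze's theorem, gives the following at any fixed tame level.

**(V)** *The groups $\varinjlim_{K_\ell}H^i(X_K,\Lambda_m)$ and $\varinjlim_{K_\ell}H^i_c(X_K,\Lambda_m)$ vanish for $i>d$. In degree $d$, the second surjects onto the first.*

The same holds for every finite local system defined by the level. Indeed, such a system is a quotient of the direct image of a constant sheaf from a finite cover, and we can use descending induction on $i$.

### 2.2. Partial Frobenius operators

Let $p\notin S$, and fix $\iota:\overline{\mathbb Q}\to\overline{\mathbb Q}_p$. By [DHKZ] (1.4 and section 5), the cohomology complex with torsion coefficients and infinite level at $p$ is $i_1^*T_\mu(\mathcal F)[-d](-d/2)$. Here $T_\mu$ is the Hecke operator of Fargues and Scholze [FS] on $\mathrm{Bun}_G$. The sheaf $\mathcal F$ is the direct image from the Igusa stack of the coefficient system, which may be any finite local system defined by the level away from $p$.

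Write $G_{\mathbb Q_p}=\prod_{v|p}G_v$ and $\mu=(\mu_v)$. Let $W_v$ be the Weil group of the field of definition of $\mu_v$. Then $T_\mu$ is the composite of the $T_{\mu_v}$. Distributing the Tate twist among the factors gives:

**(F1)** *The groups $W_v$ act on the cohomology complex, functorially in the coefficient system. The actions $w\mapsto w_v$ commute with each other and with the Hecke operators. An element $w\in\Gamma'$ of the local Weil group acts by $\prod_vw_v$.*

**(F2)** *At hyperspecial level, $w_v$ is killed by the Hecke polynomial of $(\mu_v,w)$.*

These are theorem IV and corollary V of [DHKZ], where $p$ is assumed to split in $F$. Only the product decomposition of $G_{\mathbb Q_p}$ is needed: (F1) is [FS] IX.2 for the finite set of places $v$, and (F2) is the Cayley–Hamilton identity of [Ko2] for $T_{\mu_v}$.

Suppose that $\iota\tau(E)\subset\mathbb Q_p$ for some $\tau\in\Sigma$, and let $v$ be the place of $F$ induced by $\iota\tau$. Then $W_v=W_{\mathbb Q_p}$. For a Frobenius element $\varphi\in W_{\mathbb Q_p}$, we call $\varphi_v$ a *partial Frobenius operator*. It corresponds to $\varphi$, seen in the factor $\mathrm{Gal}(\overline{\mathbb Q}/\tau E)$ of $\Pi^0$. These elements generate a dense subgroup of $\Pi^0$, even if finitely many $p$ are omitted.

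### 2.3. Galois representations

We choose a compact open subgroup $J\subset G(\mathbb Q_\ell)/C_\ell$ that embeds in $(G/Z_1)(\mathbb Q_\ell)$, and a smooth irreducible representation $\sigma$ of $J$.

In case (Q), take $J$ small and $\sigma=1$. In case (U), fix $v|\ell$. We require that every irreducible representation containing $\sigma^*$ have, at $v$, a parameter whose base change is irreducible on the Weil group.

* If $v$ splits, take a cuspidal representation of $\mathrm{GL}_n$ of the residue field.
* Otherwise take an irreducible conjugate self-dual parameter of the right sign. One is obtained by inducing a generic conjugate self-dual character from $F'E_v$, where $F'/F_v$ has degree $n$ and does not contain $E_v$. Its packet consists of a supercuspidal representation [Moe]. This is compactly induced [St], and we let $\sigma^*$ be the inducing representation.

Say that $\pi$ is *of type $\sigma$* if it is a discrete automorphic representation of $G$, cohomological for a representation of $G/Z_1$, and $\pi_\ell$ contains $\sigma^*$.

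**(G)** *Let $\pi$ be of type $\sigma$. Suppose that, at some unramified prime $p$ totally split in $E$, no two Satake eigenvalues at the same place have ratio $p$. Then there is an irreducible $\rho_\pi:\mathrm{Gal}(\overline{\mathbb Q}/E)\to\mathrm{GL}_n(\overline{\mathbb Q}_\ell)$ attached to $\pi$. It has distinct Hodge–Tate weights, and is unramified at the primes $\ne\ell$ where $\pi$ and $G$ are.*

In case (Q), $\pi$ transfers to a Hilbert cusp form, and this is classical (cf [Sk]). In case (U), $\pi$ has a generic parameter. By [Mok] and [KMSW], its base change is supercuspidal at $v$, hence cuspidal. Irreducibility follows from local-global compatibility [Car]. This is our only use of the endoscopic classification; for the twisted weighted fundamental lemma on which it rests, see [HD].

Let $R_\tau$ be $\bigwedge^{k_\tau}\rho_\pi$, transported by $\tau$. We normalize it by duality and an integral Tate twist, so that the Hecke polynomial in (F2), evaluated on $\pi$, is the characteristic polynomial of $w$ on $\bigotimes R_\tau$, the product being over the $\tau$ inducing $v$. By tensor induction, $R_\pi=\bigotimes_{\tau\in\Sigma}R_\tau$ is a representation of $\Gamma^{\rm pl}$.

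### 2.4. Equidistribution

For a finite set $\Theta$ of primes where the level is hyperspecial, let $\mathbb T_\Theta$ be the spherical Hecke algebra of $G^{\rm der}(\mathbb Q_\Theta)$. It is the ring of polynomial functions of the adjoint Satake parameters, and it is a domain. It acts on the cohomology of $X_K$.

Let $P\subset J$ be a uniform principal congruence subgroup, let $P_s=P^{\ell^s}$, and fix a tame level $K^\ell$. Write $H^d_!$ for the image of $H^d_c$ in $H^d$.

**(P)** *If $h\in\mathbb T_\Theta$ is non-zero and $V_\lambda$ has regular highest weight, the cokernel of $h$ on $H^d_!(X_{K^\ell P_s},V_\lambda)$ has dimension $o([P:P_s])$.*

Indeed, $h$ preserves connected components, so by 2.1 it suffices to consider finitely many towers for $G^{\rm der}$. In such a tower the Satake parameters of the cuspidal cohomology equidistribute for the Plancherel measure ([Shi], section 4). The zero set of $h$ is closed and has measure zero.

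## 3. Auxiliary primes

Let $N\geq1$. An *auxiliary set of depth $N$* is a set $Q=\{q_1,\dots,q_r\}$ of primes outside $S$, totally split in $E_0$ and congruent to $1$ modulo $\ell^N$. Put
$$\mathbb G=\prod_j\prod_{v|q_j}\mathrm{PGL}_n(\mathbb F_{q_j}).$$
Shrinking the level at $Q$ gives a $\mathbb G$-cover of $X_K$, so every $\mathcal O[\mathbb G]$-module defines a local system.

Let $TU$ be a Borel subgroup of $\mathbb G$ and $W$ the Weyl group. The order of $W$ is prime to $\ell$. Let $\Delta$ be the maximal $\ell$-quotient of $T$. For an $\mathcal O[\Delta]$-module $M$, put
$$\mathrm{Ind}(M)=\mathcal O[\mathbb G/U]\otimes_{\mathcal O[T]}M .$$

Let $\mathcal X$ be the cocharacter lattice of the torus, and let $A_\infty=\mathcal O[[\mathcal X\otimes\mathbb Z_\ell]]$. This is a power series ring depending only on $r$; call its maximal ideal $\mathfrak m$. A choice of generators of the $\mathbb F_{q_j}^\times$ gives a $W$-equivariant surjection $A_\infty\to\mathcal O[\Delta]$. Put
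$$f_j=\prod_\alpha(1-[\alpha^\vee])\in A_\infty^W,$$
where $\alpha^\vee$ runs over all coroots of the factors above $q_j$. The $f_j$ involve disjoint sets of variables and are non-zero modulo the maximal ideal of $\mathcal O$. So $\ell,f_1,\dots,f_r$ is a regular sequence.

**Proposition 3.1.** *There is an integer $a$, depending only on the Shimura datum, with the following property. For all $Q$, $j$ and $K$, every finite $\mathcal O[\Delta]$-module $M$ and every finite $L$, the element $f_j^a$ kills $H^i_c(X_K,\mathrm{Ind}(M)\otimes L)$ for $i>d$, and kills $H^i(X_K,\mathrm{Ind}(M)\otimes L)$ for $i<d$.*

*Proof.* By Poincaré duality it is enough to treat $H_c$. Write $q=q_j$.

By Shapiro's lemma, we are computing the cohomology of $M\otimes L$ at Iwahori level at $Q$. This local system becomes constant on a finite Galois cover. We may take its level at $Q$ to be the kernel of the map from the Iwahori subgroup to $\Delta$, and its level at $S$ as small as we like. The element $f_j$ is central in the group ring of the cover. Resolve $M\otimes L$ on the left by free modules over this group ring with coefficients in $\Lambda_m$. Since $H^i_c=0$ for $i>2d$, it suffices to treat the cover with coefficients $\Lambda_m$, at the cost of multiplying $a$ by $d$.

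The element $f_j$ involves only coroots, so it preserves connected components. As $\ell\nmid n$, the $\ell$-part of the torus of $G^{\rm der}(\mathbb F_q)$ maps isomorphically to the factor of $\Delta$ at $q$. By 2.1 we may therefore replace $G$ by the PEL group $G'=\mathrm{GU}(V_0)$. Its level at $q$ is the largest subgroup $I'$ of an Iwahori subgroup whose pro-order is prime to $\ell$.

We have $G'(\mathbb Q_q)=\mathbb Q_q^\times\times\prod_{v|q}\mathrm{GL}_n(\mathbb Q_q)$. We use Mantovan's formula for compactly supported cohomology with infinite level at $q$ ([DHKZ], theorem 5.4.2, and [HL], section 3). This complex has a finite filtration indexed by the Newton strata $b$, whose number is bounded independently of $q$. Up to shift, the graded pieces are $i_1^*T_\mu i_{b!}(\mathcal A_b)$. Here $\mathcal A_b$ is the cohomology of the partial minimal compactification of the Igusa variety, with coefficients extended by zero. It is a complex of smooth representations of $G'_b(\mathbb Q_q)$, with cohomology in at most $2d+1$ degrees.

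For the ordinary $b$, the graded piece is the cohomology of a zero-dimensional stratum of the flag variety, with stalks $\mathcal A_b$. The partial compactification is affine of dimension $d$, so this piece lies in degrees $\le d$ (loc. cit., cf [Ko1]).

Define an element $z$ of the spectral Bernstein center of $G'$ as follows. The parameters on which inertia acts through a pro-$\ell$ quotient form an open and closed subset. Outside it, put $z=0$. On it, put
$$z=\prod_{v|q}\prod_{i\ne i'}(1-\zeta_{v,i}/\zeta_{v,i'}),$$
where the $\zeta_{v,i}$ are the eigenvalues of an inertia element corresponding to the chosen generator of $\mathbb F_q^\times$. By [FS] IX.5 and IX.7.2, $z$ acts on sheaves on $\mathrm{Bun}_{G'}$ and commutes with $T_\mu$. On the stratum $b$ it acts through an element $z_b$ of the Bernstein center of $G'_b$ over $\mathcal O$.

Suppose $b$ is not ordinary. Then $G'_b$ has a factor $\mathrm{GL}_e(D)$ with $D$ a non-commutative division algebra. The parameters of its irreducible $\overline{\mathbb Q}_\ell$-representations are the usual ones [HKW]. Consider one on which inertia acts through an $\ell$-group. It is a sum of characters, because $q\equiv1\pmod\ell$ and $\ell>n$. It then contains a Steinberg segment of length at least $2$, so two of the $\zeta_{v,i}$ coincide. Thus $z_b$ vanishes on every irreducible $\overline{\mathbb Q}_\ell$-representation, and so $z_b=0$. It follows that $z^{2d+1}$ kills $\mathcal A_b$, and hence kills the graded piece.

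So a bounded power of $z$ kills $H^i_c$ for $i>d$. Taking $I'$-invariants is exact. On these invariants $z$ acts as $f_j$: the identity takes place in a Hecke algebra over $\mathcal O$, and can be checked on subquotients of tame principal series over $\overline{\mathbb Q}_\ell$. ∎

Put $A^{\rm gen}=\mathcal O[\Delta]/\mathrm{Ann}(f_1)$. This ring is free over $\mathcal O$, and $f_1$ divides a power of $\ell$ in it.

**Lemma 3.2.** *Let $M$ be a finite $A_\infty\rtimes W$-module. If the depth $N$ is large enough in terms of $M$, then:*

*(i) $M$ is an $A^{\rm gen}$-module;*

*(ii) $W$ acts on $\mathrm{Ind}(M)$, functorially in $M$, and commutes with $\mathbb G$ and $A_\infty^W$;*

*(iii) if $M=\Lambda_m$ with trivial actions, then $\mathrm{Ind}(M)^W=\Lambda_m$.*

*Proof.* Suppose $\mathfrak m^c$ kills $M$. By the Artin–Rees lemma, $(\mathfrak m^{c'}:f_1)\subset\mathfrak m^c$ for some $c'$. For large $N$ the kernel of $A_\infty\to\mathcal O[\Delta]$ lies in $\mathfrak m^{c'}$. This gives (i).

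Let $T_w$ be the standard $\mathbb G$-endomorphisms of $\mathcal O[\mathbb G/U]$ attached to permutation matrices. They satisfy the braid relations and normalize $T$. For a simple reflection $s=s_\alpha$ above $q$, they satisfy Yokonuma's relation
$$T_s^2=q+T_s\,\epsilon\sum_{x\in\mathbb F_q^\times}\alpha^\vee(x),\qquad \epsilon\in T,\quad\epsilon^2=1 .$$
For large $N$, both $q-1$ and the sum kill $M$. So the operators $T_s\otimes s$ define an action of $W$, which gives (ii).

For $M=\Lambda_m$, the operator $1+T_s$ is summation over the fibers of the map to the partial flag variety of $s$. So a function on the flag variety is $W$-invariant if and only if it is constant on all these fibers, that is, constant. ∎

## 4. The middle degree

Fix $Q$. For a torsion $\mathcal O[\mathbb G]$-module $V$, put $\widetilde H^i(V)=\varinjlim_{K_S}H^i(X_K,V)$. By (V), the functor $\widetilde H^d$ is right exact.

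Let $\Phi$ be the free product of $\Gamma$ and of one infinite cyclic group for each partial Frobenius operator at a prime outside $S\cup Q$. It acts on $\widetilde H^i(V)$, and it maps to $\Pi$ with dense image.

Let $\widetilde H^d(V)^\flat$ be the set of vectors fixed by the inverse image of some open subgroup of $\Pi$. It is a smooth representation of $G_S\times\Pi$, functorial in $V$. On it, $\Gamma$ and the partial Frobenius operators act through $\Pi$.

**Proposition 4.1.** *For every finite $A^{\rm gen}$-module $M$ and every $j$,*
$$f_j^a\,\widetilde H^d(\mathrm{Ind}\,M)\subset\widetilde H^d(\mathrm{Ind}\,M)^\flat .$$

We first set up notation. Put $\mathcal E=\mathrm{Ind}(A^{\rm gen})$. Fix a sufficiently small tame level $K^\ell$, and let
$$D=\varinjlim_{K_\ell}H^d(X_{K^\ell K_\ell},\mathcal E\otimes\mathcal K/\mathcal O),\qquad \widehat D=\mathrm{Hom}_{\mathcal O}(\mathcal K,D).$$
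Define $D_c$ in the same way with compact supports. By (V), $D$ is divisible and is a quotient of $D_c$. The space $\widehat D$ is an admissible Banach representation of $J$. Every $\mathcal O$-linear map from a $\mathcal K$-vector space to $D$ lifts uniquely to $\widehat D$.

We may enlarge $\mathcal K$, so we assume that $\sigma$ and the irreducible algebraic representations $V_\lambda$ of $G/Z_1$ are defined over it. Let $\mathcal M$ be the space of functions on $J$ spanned by the matrix coefficients of all the $\sigma\otimes V_\lambda$. For a finite set $\Theta$ of primes outside $S\cup Q$, let $\Phi_\Theta\subset\Phi$ be generated by $\Gamma$ and the partial Frobenius operators at primes in $\Theta$.

**Lemma 4.2.** *(i) The natural map $H^d_!(X_{K^\ell J},\mathcal E\otimes\mathcal M)\to D$ is surjective.*

*(ii) Every non-zero $h\in\mathbb T_\Theta$ with integral coefficients is surjective on $D$.*

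**Lemma 4.3.** *There is a finite set $\Theta_0$ such that, for every finite $\Theta\supset\Theta_0$, there is a non-zero $h_\Theta\in\mathbb T_\Theta$ with the following property. Let $\pi$ be of type $\sigma$ and unramified outside $S\cup Q$, with $h_\Theta(\pi)\ne0$. Let $\mathcal V\subset\widehat D\otimes\overline{\mathbb Q}_\ell$ be a finite-dimensional $\Phi$-stable subspace on which the unramified Hecke algebra acts as on $\pi$. Then $\Phi_\Theta$ acts on $\mathcal V$ through a representation $R_\pi\otimes u$ of $\Pi$, where $u$ factors through $\Pi/\Pi^0$.*

*Proof of the proposition.* We first show that $\Phi$ acts on $D$ through a smooth action of $\Pi$.

Interior cohomology is a semisimple Hecke module whose eigenvalues come from discrete automorphic representations. By lemma 4.2, $D$ is the image of $h_\Theta H^d_!(X_{K^\ell J},\mathcal E\otimes\mathcal M)$. The isotypic subspaces of $\widehat D$ for finite-dimensional representations of $J$ are finite-dimensional and $\Phi$-stable. So $D$ is the sum of the images of finite-dimensional $\Phi$-stable subspaces of $\widehat D$, each of which becomes, over $\overline{\mathbb Q}_\ell$, a direct sum of spaces $\mathcal V$ as in lemma 4.3.

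The reductions of the eigenvalues that occur also occur in the finite module $D[\ell]^P$. So the semisimplified residual representations of the $\rho_\pi$ lie in a finite set. Hence there is a finite extension of $E$ over which all the $\rho_\pi$, and the cyclotomic character, have pro-$\ell$ image. They are all unramified outside $S\cup Q$. They therefore factor through a single quotient of $\mathrm{Gal}(\overline{\mathbb Q}/E)$ that is virtually pro-$\ell$ and topologically finitely generated.

Let $\overline\Pi$ be the quotient of $\Pi$ obtained by replacing each factor of $\Pi^0$ with this group. For $\Theta$ large, $\Phi_\Theta$ has dense image in $\overline\Pi$. By lemma 4.3, it acts on each of our finite-dimensional subspaces through a continuous representation of $\overline\Pi$. The kernel of the map from such a subspace to $D$ is an open, $\Phi_\Theta$-stable submodule, so it is $\overline\Pi$-stable. We get a smooth action of $\overline\Pi$ on $D$ that induces the action of $\Phi_\Theta$. By density, it does not change when $\Theta$ grows. So it induces the action of $\Phi$.

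Passing to the limit over $K^\ell$, we find that $\Phi$ acts on $\widetilde H^d(\mathcal E\otimes\mathcal K/\mathcal O)$ through a smooth action of $\Pi$.

By right exactness, it suffices to prove the proposition for $M=A^{\rm gen}/\ell^m$. The kernel of
$$\widetilde H^d(\mathcal E/\ell^m)\to\widetilde H^d(\mathcal E\otimes\mathcal K/\mathcal O)$$
is a quotient of $\widetilde H^{d-1}(\mathcal E\otimes\mathcal K/\mathcal O)$, so it is killed by $f_j^a$. Thus any element of $\Phi$ that fixes the image of a class $x$ also fixes $f_j^ax$. ∎

*Proof of lemma 4.2.* Since $f_1$ divides a power of $\ell$ in $A^{\rm gen}$, proposition 3.1 gives an integer $c$ with the following property:

$(*)$ $\ell^c$ kills $H^i_c(X_K,\mathcal E\otimes L)$ for all $i>d$, all $K$ and all finite $L$.

These groups are computed by a finite complex coming from a triangulation of the Borel–Serre compactification. So $(*)$ extends to compact modules $L$, and to filtered unions of such modules.

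(i) Polynomial functions are dense in the space of continuous functions on $J$, and the matrix coefficients of $\sigma$ have no common zero. So $\mathcal M$ is dense. It therefore surjects onto $C^\infty(J,\mathcal K/\mathcal O)$, and the kernel is a union of $J$-stable lattices. We have
$$D_c=H^d_c(X_{K^\ell J},\mathcal E\otimes C^\infty(J,\mathcal K/\mathcal O)).$$
By $(*)$, the cokernel of $H^d_c(X_{K^\ell J},\mathcal E\otimes\mathcal M)\to D_c$ is killed by $\ell^c$. As $D$ is a divisible quotient of $D_c$, the map to $D$ is surjective. It factors through $H^d_!$.

(ii) Let $L_\lambda$ be a lattice in a $V_\lambda$ of regular weight. Replacing $\mathcal E$ by $\mathcal E\otimes L_\lambda$ replaces $D$ by $D\otimes L_\lambda$, so we may make this change.

Choose a finite complex $C_\bullet$ of finite free $\mathcal O[[P]]$-modules such that $\mathrm{Hom}_P(C_\bullet,L)$ computes the compactly supported cohomology of $X_{K^\ell P}$ with coefficients in $\mathcal E\otimes L_\lambda\otimes L$. Then $D^\vee\subset D_c^\vee=H_d(C_\bullet)$, and $D^\vee$ has no $\ell$-torsion.

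Let $B_d=\partial C_{d+1}$. The map $\partial:C_{d+1}\to B_d$ is a cocycle of degree $d+1$. By $(*)$, there is $\beta:C_d\to B_d$ whose restriction to $B_d$ is $\ell^c$. The endomorphism $\theta=\ell^c-\beta$ of $C_d$ kills $B_d$. It induces a map $H_d(C_\bullet)\to C_d$ whose kernel is killed by $\ell^c$.

Suppose that $h$ kills some non-zero $x\in D^\vee$. Then $\theta(x)\ne0$. By Harris's theorem [Ha], the quotient of $\mathcal K[P/P_s]$ by the left ideal generated by a fixed non-zero element of $\mathcal O[[P]]$ has dimension $o([P:P_s])$. So the submodule generated by $\theta(x)$ in $C_d\otimes_{\mathcal O[[P]]}\mathcal K[P/P_s]$ has dimension at least $(1-o(1))[P:P_s]$.

Since $\theta$ kills boundaries, the translates of $x$ span a subspace of at least this dimension in the dual of $H^d_c(X_{K^\ell P_s},\mathcal E\otimes V_\lambda)$. These linear forms factor through $H^d_!$, because $x\in D^\vee$. They vanish on the image of $h$. This contradicts (P), applied on the $\mathbb G$-cover. ∎

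*Proof of lemma 4.3.* We impose finitely many conditions on $\pi$. Each is the non-vanishing of a non-zero polynomial in its adjoint Satake parameters, and $h_\Theta$ is the product of these polynomials. Fix a totally split prime $p_0\notin S\cup Q$. The first condition is the one in (G), at $p_0$.

*Step 1: large image.* The representation $\rho_\pi$ is irreducible, and its restriction to any open subgroup is multiplicity free. So it is induced from a representation, over some field $E_1$, that stays irreducible on every open subgroup. The extension $E_1/E$ has degree at most $n$ and is unramified outside $S\cup Q$, so there are finitely many possibilities.

For each possible $E_1\ne E$, choose a place of $E$ of degree one, outside $S\cup Q$, whose Frobenius has no fixed point on the embeddings of $E_1$ over $E$. Require that $\sum_{i,i'}\alpha_i/\alpha_{i'}\ne0$ for the Satake eigenvalues $\alpha_i$ there. Then the trace of this Frobenius is non-zero, which excludes $E_1$. Let $\Theta_0$ consist of $p_0$ and the primes below these places.

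Let $\mathcal G$ be the Zariski closure of the image of $\Gamma'$ in $\prod_\Sigma\mathrm{PGL}_n$. Its identity component $\mathcal G^0$ is now semisimple, with irreducible projections. There are finitely many conjugacy classes of such subgroups. Each has trivial centralizer, hence finite index in its normalizer. Each proper one has smaller rank, because we are in type $A$.

So if $\mathcal G^0$ is proper, a bounded power of the Satake parameter at $p_0$ is conjugate into one of finitely many proper subtori. We exclude this by a polynomial condition. Then $\mathcal G=\prod_\Sigma\mathrm{PGL}_n$, and $R=R_\pi$ is irreducible on $\Gamma'$.

*Step 2: the Galois action.* By (F1), (F2) and the Čebotarev theorem, every $\gamma\in\Gamma'$ acts on $\mathcal V$ by an operator killed by the characteristic polynomial of $R(\gamma)$. This relation persists on the Zariski closure $\mathcal H$ of $\Gamma'$ in $\mathrm{GL}(\mathcal V)\times\mathrm{GL}(R)$.

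The image $\mathcal H'$ of $\mathcal H$ in $\mathrm{GL}(R)$ is generated by the image of $\prod\mathrm{SL}_n$ and by a group of scalars. The kernel $\mathcal U$ is unipotent, by the relation. Write $\mathcal H=\mathcal H'\ltimes\mathcal U$, and let $\mathcal T$ be a maximal torus of the derived group of $\mathcal H'$. The weights of $\mathcal T$ on $R$ have multiplicity one and form a single Weyl orbit.

Consider a character, occurring in $\mathcal V$, of the group generated by $\mathcal T$ and the scalars of $\mathcal H'$. On each connected component of that group it agrees with a weight of $R$. Restricting to $\mathcal T$ shows that it is the same weight on all components. Hence $\mathcal V$ is a multiple of $R$ as a representation of $\mathcal H'$.

The center of $\prod\mathrm{SL}_n$ therefore acts trivially on $\mathrm{Lie}\,\mathcal U\subset\mathrm{End}(\mathcal V)$. If $\mathcal U\ne1$, then $\mathrm{Lie}\,\mathcal U$ contains a non-zero vector $y$ fixed by $\mathcal T$. Take $t\in\mathcal T$ with distinct eigenvalues on $R$. Then $t\exp(y)$ is not semisimple, but it is killed by a separable polynomial. This is impossible, so $\mathcal U=1$.

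Thus $\mathcal V$ is a multiple of $R$ as a representation of $\Gamma'$. By Schur's lemma, $\Gamma$ acts by $R\otimes u$, with $u$ a representation of $\Gamma/\Gamma'=\Pi/\Pi^0$. This formula defines an action of $\Pi$.

*Step 3: partial Frobenius operators.* Let $\varphi_v$ be a partial Frobenius operator at $p\in\Theta$, attached to $\tau$. Choose $e\geq1$ with $\gamma=\varphi^e\in\Gamma'$. Let $\alpha$ run over the eigenvalues of $R_\tau(\varphi)$, and $\beta$ over those of $\bigotimes_{\tau'\ne\tau}R_{\tau'}(\gamma)$.

Require that $\alpha^e\beta\ne\alpha'^e\beta'$ whenever $\alpha$ and $\alpha'$ belong to different weights. This is a non-trivial polynomial condition, because no other element of $\Sigma$ induces $v$. There are finitely many such conditions for each $p$.

By (F1) and (F2), $\gamma$ acts on $\mathcal V$ as the product of $\varphi_v^e$ and a commuting operator whose eigenvalues are among the $\beta$. Also $\varphi_v$ is killed by the separable polynomial with roots $\alpha$. So its $\alpha$-eigenspace is the sum of the generalized eigenspaces of $\gamma$ for the eigenvalues $\alpha^e\beta$. The operator given by the action of $\varphi\in\Pi^0$ has the same description. Hence the two are equal. ∎

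## 5. Lifting the complex

We now prove theorem 1.1. Fix $r\ge2d+3$. Choose pairwise disjoint auxiliary sets $Q_N$ of depth $N$ and cardinality $r$, for all $N\geq 1$.

### 5.1. Passing to the limit

For $H=\Gamma$ or $\Pi$, let $\mathcal A(H)$ be the abelian category of sequences, indexed by $N$, of smooth torsion representations of $G_S\times H$. A morphism is a sequence of morphisms defined for large $N$, and two are identified if they agree for large $N$. Put
$$\widehat{\mathcal A}(H)=\mathrm{Ind}\,\mathrm{Pro}\,\mathcal A(H).$$
Restriction from $\Pi$ to $\Gamma$ is exact and faithful on all these categories.

**Lemma 5.1.** *Let $Z\in D^b(\widehat{\mathcal A}(\Pi))$, with an isomorphism between its restriction to $\Gamma$ and an object of $D^b(\mathcal A(\Gamma))$. Then $Z$ comes from $D^b(\mathcal A(\Pi))$, and the isomorphism comes from $D^b(\mathcal A(\Gamma))$.*

*Proof.* By [KS], theorem 15.3.1, and its dual, $D^b(\mathcal A)$ is equivalent to the full subcategory of $D^b(\widehat{\mathcal A})$ of complexes with cohomology in $\mathcal A$. So we may assume that $Z$ is a single object, say an ind-object $(Z_b)$ of pro-objects.

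After restriction to $\Gamma$ it is constant. So, after restriction, some $Z_b\to Z$ is a split epimorphism. Its kernel is a direct summand of $Z_b$, and hence dies in some $Z_{b'}$. The map $\mathrm{Im}(Z_b\to Z_{b'})\to Z$ is therefore an isomorphism after restriction, and so is an isomorphism. Thus $Z$ is a pro-object. The dual argument shows that it lies in $\mathcal A(\Pi)$. ∎

Let $\mathbf C_N$ be a bounded below complex of injectives representing the analogue of $\widetilde C$ for the $\mathbb G$-cover attached to $Q_N$. It is a complex of representations of $G_S\times\mathbb G\times\Gamma$. For a finite $A_\infty\rtimes W$-module $M$ and large $N$, the complex
$$\mathrm{Hom}_{\mathbb G}\big((\mathrm{Ind}(M)^W)^\vee,\mathbf C_N\big)$$
is termwise exact in $M$. Its cohomology groups are the $\widetilde H^i(\mathrm{Ind}(M)^W)$, which vanish outside $[0,d]$.

Let $\mathcal C(M)$ be its truncation $\tau_{\le d}$, seen as a complex in $\mathcal A(\Gamma)$. Let $\mathcal H(M)=H^d\mathcal C(M)$. Let $\mathcal H^\flat(M)\in\mathcal A(\Pi)$ be given by the subspaces of section 4. Lemma 3.2 and propositions 3.1 and 4.1 give:

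1. $\mathcal C(\Lambda_m)$ is quasi-isomorphic to the constant sequence $\widetilde C_m$;
2. every $f_j^a$ kills $H^i\mathcal C(M)$ for $i\neq d$, and kills $\mathcal H(M)/\mathcal H^\flat(M)$.

Now let $M$ be any $A_\infty\rtimes W$-module, and write it as the union of its finitely generated submodules $M_i$. Attach to it the ind-pro-system of finite modules $(M_i/\mathfrak m^cM_i)_{i,c}$. This operation is exact, by the Artin–Rees lemma. It extends $\mathcal C$, $\mathcal H$ and $\mathcal H^\flat$ to all $A_\infty\rtimes W$-modules, with values in $\widehat{\mathcal A}$. We apply them to bounded complexes by taking total complexes.

Property 2 persists. Also, if $M^\bullet$ has cohomology in degrees $[i,i']$, then $\mathcal C(M^\bullet)$ has cohomology in degrees $[i,i'+d]$.

### 5.2. The Hartogs argument

Take a resolution of $\mathcal O$ by finitely generated projective $A_\infty\rtimes W$-modules; these are free over $A_\infty$. Keep only the terms in degrees $-(d+1),\dots,0$, and call the resulting complex $\mathcal R$. Put $\mathcal R_m=\mathcal R\otimes\Lambda_m$. Let $\mathcal I_m$ be the total complex of the Čech complex
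$$\bigoplus_j\mathcal R_m[1/f_j]\to\bigoplus_{j<j'}\mathcal R_m[1/f_jf_{j'}]\to\cdots\to\mathcal R_m[1/f_1\cdots f_r],$$
whose first term is placed in degree $0$. There are maps
$$\Lambda_m\longleftarrow\mathcal R_m\longrightarrow\mathcal I_m .$$

The fiber of the first map has cohomology only in degree $-(d+1)$. The sequence $f_1,\dots,f_r$ is regular on every term of $\mathcal R_m$. So the cone of the second map has cohomology only in degrees $\ge(r-1)-(d+1)\ge d+1$.

After applying $\mathcal C$, the fiber lies in degrees $\le-1$ and the cone in degrees $\ge d+1$. Therefore
$$\mathcal C(\Lambda_m)\simeq\tau_{[0,d]}\,\mathcal C(\mathcal I_m).$$

Every term of $\mathcal I_m$ is a direct sum of modules on which some $f_j$ is invertible. By property 2, the natural maps
$$\mathcal C(\mathcal I_m)\longrightarrow\mathcal H(\mathcal I_m)[-d]\longleftarrow\mathcal H^\flat(\mathcal I_m)[-d]$$
are quasi-isomorphisms. So
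$$Z_m=\tau_{[0,d]}\big(\mathcal H^\flat(\mathcal I_m)[-d]\big)$$
is an object of $D^b(\widehat{\mathcal A}(\Pi))$ whose restriction to $\Gamma$ is the constant sequence $\widetilde C_m$.

By lemma 5.1, $Z_m$ and this identification are represented by bounded complexes and quasi-isomorphisms in $\mathcal A$. For all large $N$, their $N$-th terms give an object $Y_{m,N}\in D^b(G_S\times\Pi)$ with an isomorphism $Y_{m,N}|_\Gamma\simeq\widetilde C_m$.

The construction is functorial in $\Lambda_m$. So the map $\widetilde C_m\to\widetilde C_{m+1}$ lifts to $Y_{m,N}\to Y_{m+1,N}$ for large $N$.

Forget the action of $\Gamma$. The identification of $\mathcal C(\Lambda_m)$ with $\tau_{[0,d]}(\mathcal H(\mathcal I_m)[-d])$ is then functorial in $\mathbf C_N$ as an object of the derived category. A given prime $p\notin S$ lies outside $Q_N$ for large $N$. By (F1), a partial Frobenius operator at $p$ is then an endomorphism of $\mathbf C_N$ in that category. On $\mathcal H^\flat(\mathcal I_m)$ it acts as its image in $\Pi$. So the two agree on $\widetilde C_m$, for large $N$.

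### 5.3. Independence of the choices

Let $(Q'_N)$ be a second sequence with $Q_N\cap Q'_N=\varnothing$. Mark with a double prime the objects attached to $Q_N\cup Q'_N$.

An $A_\infty\rtimes W$-module is an $A''_\infty\rtimes W''$-module by inflation, and it defines the same local system in both roles. By projectivity there is a map $\mathcal R''\to\mathcal R$ over $\mathcal O$. The new elements $f_j$ act by zero on $\mathcal R$, so this induces a map $\mathcal I''_m\to\mathcal I_m$. Omitting the primes of $Q'_N$ from $\Phi$ does not alter the action of $\Pi$ on $\mathcal H^\flat(\mathcal I_m)$, by density.

We obtain a morphism $Z''_m\to Z_m$ compatible with the identifications with $\widetilde C_m$. It is therefore an isomorphism. By symmetry $Z_m\simeq Z'_m$. Taking $Q'_N=\varnothing$ shows in the same way that the choice of $\mathcal R$ does not matter.

It follows that the isomorphism class of the lift $Y_{m,N}$ is constant for large $N$. Otherwise we could find sequences $N_i\ne N_i'$ tending to infinity with non-isomorphic lifts. The comparison of $(Q_{N_i})_i$ with $(Q_{N'_i})_i$ would then give a contradiction.

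Call this lift $Y_m$. Any two sequences of auxiliary sets have termwise disjoint subsequences, so $Y_m$ does not depend on the sequence. The remaining assertions of theorem 1.1 were proved in 5.2. ∎

## 6. Applications

*Proof of theorems A and B.* For $L$ as in 1.2, the Hochschild–Serre spectral sequence gives
$$R\Gamma(X_K,L)=R\mathrm{Hom}_{K_S/C_S}(L^\vee,\widetilde C).$$
So $R\mathrm{Hom}_{K_S/C_S}(L^\vee,Y)$ is the required lift. For a lattice $L$, it is the derived limit of the lifts for the $L/\ell^m$. It is functorial in $L$, in $K_S$, and for Hecke correspondences at $S$.

For finite $L$, its cohomology is the limit over $m$ of the corresponding groups for $Y_m$. So the statement about partial Frobenius operators follows from theorem 1.1. It extends to lattices by passing to the inverse limit. This proves theorem A.

Finally, $\Pi=\Gamma^{\rm pl}$ exactly when $\Gamma$ surjects onto $\mathfrak S$. In case (Q) this holds if the Galois closure of $F$ has group $S_g$. This proves theorem B. ∎

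**Remark 6.1.** We also have $\Pi=\Gamma^{\rm pl}$ in case (U) when the $k_\tau$ are pairwise distinct, or when the Galois closure of $E$ has the largest possible group $(\mathbb Z/2)^g\rtimes S_g$.

**Remark 6.2.** The $d$-th power of the cyclotomic character $\varepsilon$ extends to $\Gamma^{\rm pl}$ as $\prod_\tau\varepsilon(g_\tau)^{k_\tau(n-k_\tau)}$. So Poincaré duality gives theorem A for cohomology with compact support as well. The plectic cohomology $R\Gamma(\Pi,R\Gamma(X_K,L))$ proposed in [NS] is now defined, and it maps to the absolute étale cohomology of $X_K$.

The last statement needs no hypothesis on the size of the image of $\overline\rho$, nor on the irreducibility of its tensor induction.

**Corollary 6.3.** *In case (Q), let $\overline\rho:\mathrm{Gal}(\overline{\mathbb Q}/F)\to\mathrm{GL}_2(k)$ be absolutely irreducible and unramified outside $S$, where $k$ is the residue field of $\mathcal O$. Let $L$ be a $k$-local system as in 1.2. Let $H\subset H^i(X_K,L)$ be the subspace on which the Hecke polynomials outside $S$ are the characteristic polynomials of Frobenius for $\overline\rho$. Then, as a representation of $\Pi^0$ and hence of $\Gamma'$, the space $H$ is a direct sum of copies of $\bigotimes_{\tau\in\Sigma}\overline\rho^{\,\tau}$.*

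*Proof.* The partial Frobenius operators commute with the Hecke operators, so $\Pi^0$ preserves $H$. By (F2) and density, each element of each factor of $\Pi^0$ is killed on $H$ by its characteristic polynomial in $\overline\rho$. By the theorem of Boston, Lenstra and Ribet [BLR], the group algebra of each factor acts through $M_2(k)$. These actions commute, so $H$ is a module over the tensor product of these matrix algebras. ∎

## References

[BLR] N. Boston, H. Lenstra, K. Ribet, *Quotients of group rings arising from two-dimensional representations*, C. R. Acad. Sci. Paris 312 (1991).

[Car] A. Caraiani, *Monodromy and local-global compatibility for $l=p$*, Algebra Number Theory 8 (2014).

[DHKZ] P. Daniels, P. van Hoften, D. Kim, M. Zhang, *Igusa stacks and the cohomology of Shimura varieties II*, arXiv:2603.24921.

[EP] M. Emerton, V. Paškūnas, *On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras*, J. Éc. polytech. Math. 7 (2020).

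[FN] K. Fayad, J. Nekovář, *Semisimplicity of certain Galois representations occurring in étale cohomology of unitary Shimura varieties*, Amer. J. Math. 141 (2019).

[FS] L. Fargues, P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.

[Ha] M. Harris, *$p$-adic representations arising from descent on abelian varieties*, Compositio Math. 39 (1979); correction, 121 (2000).

[HD] C. Halleck-Dubé, *The weighted fundamental lemma for non-split groups*, arXiv:2611.26750.

[HJ] D. Hansen, C. Johansson, *Perfectoid Shimura varieties and the Calegari–Emerton conjectures*, arXiv:2011.03951.

[HKW] D. Hansen, T. Kaletha, J. Weinstein, *On the Kottwitz conjecture for local shtuka spaces*, Forum Math. Pi 10 (2022).

[HL] L. Hamann, S. Y. Lee, *Torsion vanishing for some Shimura varieties*, arXiv:2309.08705.

[JP] Y. Jiang, L. Pan, *Plectic Lie algebra action on Hilbert modular varieties*, arXiv:2609.34465.

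[KMSW] T. Kaletha, A. Mínguez, S. W. Shin, P.-J. White, *Endoscopic classification of representations: inner forms of unitary groups*, arXiv:1409.3731.

[Ko1] T. Koshikawa, *On the generic part of the cohomology of local and global Shimura varieties*, arXiv:2106.10602.

[Ko2] T. Koshikawa, *Eichler–Shimura relations for local Shimura varieties*, arXiv:2106.10603.

[KS] M. Kashiwara, P. Schapira, *Categories and sheaves*, Springer, 2006.

[KT] C. Khare, J. Thorne, *Potential automorphy and the Leopoldt conjecture*, Amer. J. Math. 139 (2017).

[Le] M. Leonhardt, *Plectic Galois action on CM points and connected components of Hilbert modular varieties*, arXiv:2001.11097.

[LH1] S. D. Li-Huerta, *The plectic conjecture over function fields*, arXiv:2106.05382.

[LH2] S. D. Li-Huerta, *The plectic conjecture over local fields*, arXiv:2208.09962.

[Moe] C. Mœglin, *Classification et changement de base pour les séries discrètes des groupes unitaires $p$-adiques*, Pacific J. Math. 233 (2007).

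[Mok] C. P. Mok, *Endoscopic classification of representations of quasi-split unitary groups*, Mem. Amer. Math. Soc. 235 (2015).

[Mor] S. Morel, *On the cohomology of certain non-compact Shimura varieties*, with an appendix by R. Kottwitz, Ann. of Math. Studies 173 (2010).

[Ne] J. Nekovář, *Eichler–Shimura relations and semisimplicity of étale cohomology of quaternionic Shimura varieties*, Ann. Sci. Éc. Norm. Supér. 51 (2018).

[NS] J. Nekovář, A. Scholl, *Introduction to plectic cohomology*, Contemp. Math. 664 (2016).

[Shi] S. W. Shin, *Automorphic Plancherel density theorem*, Israel J. Math. 192 (2012).

[Sk] C. Skinner, *A note on the $p$-adic Galois representations attached to Hilbert modular forms*, Doc. Math. 14 (2009).

[St] S. Stevens, *The supercuspidal representations of $p$-adic classical groups*, Invent. Math. 172 (2008).
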